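\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{defin}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
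\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}

\begin{document}

\title[Connecting geodesics and rigidity]
{Uniqueness of connecting geodesics and rigidity of compact locally symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A riemannian manifold has no conjugate points if each homotopy class of paths between two points contains exactly one geodesic. We prove that this property forces the metric to be locally symmetric on every compact, irreducible quotient of a product of two or more hyperbolic planes, and on the quotients of $\SL(p,\R)/\SO(p)$ defined by division algebras of prime degree $p\ge 3$. No assumption is made on the curvature.
\end{abstract}

\maketitle

\section{Introduction: The problem and the main results} \label{intro}

Let $M$ be a closed, connected manifold with a smooth riemannian metric. Each homotopy class of paths between two given points of $M$ contains a geodesic. This geodesic is always unique iff $M$ has {\em no conjugate points}. Compact, locally symmetric spaces of euclidean and of noncompact type have this property. We ask when the property singles out the locally symmetric metrics.

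Gutkin and Schroeder \cite{GS} recognized the flat manifolds among compact, locally symmetric spaces by their connecting geodesics: only in the flat case can the geodesics between any two points be blocked by a finite set. In a space of noncompact type no pair of points can be blocked. The latter property does not distinguish the symmetric metric, since it persists for all metrics without conjugate points on the same manifold \cite{BG,LS}. In rank one, uniqueness of connecting geodesics does not distinguish it either, because negative curvature is an open condition.

Two classical theorems suggest that higher rank is different. A metric without conjugate points on a torus is flat. This is the Hopf conjecture, proved by Burago and Ivanov \cite{BI} and extended to fundamental groups of polynomial growth by Lebedeva \cite{Le}. A metric of {\em nonpositive curvature} on a compact, irreducible, locally symmetric space of higher rank is locally symmetric. This is due to Gromov and Eberlein \cite{BGS,Eb}.

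The second theorem rests on the convexity of the distance function, which is lost if we only exclude conjugate points. Croke and Schroeder \cite{CS} and Ivanov and Kapovitch \cite{IK} recovered several of its algebraic consequences. On the other hand, by the recent preprint \cite{OA}, a closed manifold without conjugate points need not carry any metric of nonpositive curvature. Here we remove the curvature assumption from the Gromov--Eberlein theorem for the following class of lattices.

\begin{defin} \label{reg_def}
Let $G=\SL(m,\R)^k$ have rank $r=k(m-1)\ge 2$. A torsion-free, cocompact, irreducible lattice $\Ga\subset G$ is {\em regular} if each of the $k$ components of each $\ga\in\Ga\setminus\{1\}$ has $m$ distinct complex eigenvalues.
\end{defin}

For $m=2$ the condition on eigenvalues is automatic. It also holds for the lattices defined by division algebras of prime degree. See section~\ref{exam_sub}. Set $X=G/K$, where $K=\SO(m)^k$.

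\medskip

Our results are these.

\medskip

\noindent 1. Let $M$ be a closed manifold without conjugate points, and suppose that a subgroup of finite index in $\pi_1(M)$ is isomorphic to a regular lattice. Then $M$ is locally symmetric. See Theorem~\ref{main_thm} and Corollary~\ref{main_cor}.

\noindent 2. The proof has two independent halves. First, the distance on the universal cover of $M$ is asymptotic to a $G$-invariant Finsler distance on $X$. See Theorem~\ref{dist_thm}. Second, a riemannian metric without conjugate points that has such asymptotics is locally symmetric. This half holds for all torsion-free cocompact lattices in $G$. See Theorem~\ref{vol_thm}.

\noindent 3. The second half depends on a sharp inequality of Blaschke--Santal\'o type on real flag manifolds. See Theorem~\ref{flag_thm}.

\medskip

We do not settle the question for lattices with singular elements, or for other semisimple groups.

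Several ideas are borrowed. Section~\ref{dist} combines the description of axes in \cite{CS} with minimizing geodesics in the style of Aubry--Mather theory. It magnifies short arithmetic progressions as Furstenberg does in \cite{Fu}. As in \cite{GS}, the main objects there are compact flats and dense unipotent orbits. Section~\ref{flag} adapts the symmetrization argument of Ball and Meyer--Pajor \cite{MP}. The passage from volume products to transport and entropy goes back to Fathi \cite{Fa}; see \cite{FGSZ} for the sphere, \cite{KLR} for other costs, and \cite{DPP} for different inequalities on flag manifolds. The volume comparison of Section~\ref{liou} follows the pattern of Berger--Kazdan \cite{Bes}, Croke \cite{Cr} and Croke--Kleiner \cite{CK}. It uses an estimate of Evans--Gomes \cite{EG}, a regularization as in \cite{Ber}, and the volume of a transport graph considered in \cite{KMW}.

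Section~\ref{prel} fixes the notation and lists the results that we quote. Sections~\ref{dist}, \ref{flag} and~\ref{liou} contain the proofs of Theorems~\ref{dist_thm}, \ref{flag_thm} and~\ref{vol_thm} respectively. In Section~\ref{rigid} we put them together and give examples.

\section{Preliminaries} \label{prel}

\subsection{Flags and Busemann vectors} \label{flag_sub}
Let $o=K\in X$ and $n=\dim X$. Let $A=\exp\fa$ be the group of positive diagonal elements of $G$, with simple roots $\alpha_1,\dots,\alpha_r$ and fundamental weights $\omega_1,\dots,\omega_r$, numbered factor by factor. We identify $\fa$ with $\fa^*$ by the trace form. A vector $\la=\sum\la_i\omega_i$ is {\em dominant} if all $\la_i\ge0$. A dominant vector is {\em regular} if all $\la_i>0$, and {\em singular} otherwise.

The representation $V_i$ with highest weight $\omega_i$ is an exterior power of one of the $k$ copies of $\R^m$. A point $x=go$ defines the norm $\|v\|_x=\|g^{-1}v\|$ on $V_i$.

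Let $\cF$ and $\cF^*$ be the quotients of $G$ by the upper and the lower triangular subgroups, with base points $\xi^0$ and $\eta^0$. Both have dimension $n-r$. The $K$-invariant probability measure on any manifold of flags is denoted by $\sigma$. A flag $\xi\in\cF$ gives unit decomposable vectors $\pm\xi_i\in V_i$, and $\eta\in\cF^*$ gives unit covectors $\pm\eta_i\in V_i^*$. We also write $\xi_i$ for the corresponding subspace. The flags are {\em opposite} if $\langle\xi_i,\eta_i\rangle\ne0$ for all $i$. We regard $g\in G$ as a {\em frame}, with the opposite flags $g^+=g\xi^0$, $g^-=g\eta^0$ and the flat $gAo$.

Define $B_\xi(x)\in\fa$ and the $G$-invariant quantity $b_\xi(x,x')$ by
$$
\omega_i(B_\xi(x))=\log\|\xi_i\|_x,\qquad b_\xi(x,x')=B_\xi(x)-B_\xi(x').
$$
Thus $b_{g^+}(go,ge^ao)=a$. The vector valued distance $\kappa(x,x')$ is the dominant $a$ such that $(x,x')=(go,ge^ao)$ for some $g$. It satisfies $\omega_i\kappa=\max_\xi\omega_ib_\xi$. The Jordan projection of $w\in G$ is $J(w)=\lim\kappa(o,w^jo)/j$. Set $\gap(w)=\min_i\alpha_i(J(w))$. If $\gap(w)>0$, then $w$ has an attracting flag $w^+\in\cF$ and a repelling flag $w^-\in\cF^*$, and $b_{w^+}(x,wx)=J(w)$ for all $x$. The {\em frames of $w$} are the $g$ with $g^\pm=w^\pm$.

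A proper subset $I\subset\{1,\dots,r\}$ defines a block structure. Let $\fa_I=\bigcap_{i\in I}\ker\alpha_i$, and let $L$ be the product of the special linear groups of the blocks. We will use two standard facts of linear algebra.

\smallskip
\noindent (P1) Let $a_j\in\fa_I$, with $\alpha_i(a_j)\to\infty$ for $i\notin I$. Let $\ell$ be block diagonal, and let $\ep_j,\ep_j'\to1$ in $G$. Then the middle factor in the block Gauss decomposition (lower, diagonal, upper) of $\ep_j\ell e^{a_j}\ep_j'$ is $(\ell+o(1))e^{a_j}$. Moreover,
$$
\ep_j\ell e^{a_j}\ep_j'=g_j\ell_je^{a_j}g_j^{-1},
$$
where $g_j\to1$, and $\ell_j\to\ell$ are block diagonal. Here $g_j$ is given by the attracting lines and repelling hyperplanes in $V_i$, $i\notin I$, which tend to the standard ones. The convergence of $\ell_j$ then follows from the first assertion.

\smallskip
\noindent (P2) If $\gap(w)>0$ and $(w^+,w^-)$ lies in a compact set of opposite pairs, then $w$ acts on $V_i$ as $\pm e^{\omega_iJ(w)}(\Pi+O(e^{-\gap(w)}))$. Here $\Pi$ is the projection onto the line $w_i^+$ along $\ker w_i^-$.

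\subsection{Lattices} \label{lat_sub}
Let $\Ga\subset G$ be a torsion-free, cocompact lattice. A general reference for what follows is \cite{WM}.

\smallskip
\noindent (L1) (Selberg) The centralizer in $G$ of a finitely generated subgroup of $\Ga$ meets $\Ga$ in a cocompact lattice of that centralizer.

\smallskip
\noindent (L2) (\cite{AMS,Ben}) There are a constant $C$ and a finite set $\Phi\subset\Ga$ such that for each $\ga\in\Ga$ some $\phi\in\Phi$ satisfies $|J(\ga\phi)-\kappa(o,\ga o)|\le C$.

\smallskip
\noindent (L3) (Moore) If $\Ga$ is irreducible, every nontrivial one-parameter subgroup of $A$ is mixing on $\Ga\backslash G$.

\smallskip
\noindent (L4) (Ratner \cite{Ra}) The closure of an orbit $xU\subset\Ga\backslash G$ of a unipotent one-parameter group is a closed orbit $xH_x$, with finite invariant measure, of a connected group $H_x\supset U$.

\smallskip
\noindent (L5) A regular lattice is arithmetic, by the theorem of Margulis, and the rational group that defines it is anisotropic. Hence the Zariski closure of any subgroup of $\Ga$ is reductive. Furthermore, for $\ga\ne1$,
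$$
\prod|\mu/\mu'-1|\ge c(\Ga)>0,
$$
where $(\mu,\mu')$ runs over the pairs of distinct eigenvalues of each component of $\ga$. Indeed, after multiplication by bounded factors, which come from the compact places, the product is the absolute norm of a nonzero algebraic integer.

\subsection{The asymptotic norm} \label{norm_sub}
From now on, $M$ is a closed manifold without conjugate points and $\pi_1(M)=\Ga$. Let $(Y,d)$ be its universal cover. All geodesics of $Y$ are minimizing. Since $M$ is aspherical, $\dim Y=n$. We fix a smooth equivariant map $f:Y\to X$; it is a quasi-isometry. For $y,z\in Y$ we write $\kappa(y,z)$, $B_\xi(y)$ and $b_\xi(y,z)$, omitting $f$.

Let $\cJ\subset\fa$ be the convex hull of the Weyl group orbits of all limit points of $\kappa(y,z)/d(y,z)$, as $d(y,z)\to\infty$. It is the unit ball of a norm, $N$. Let $h$ be the dual norm. For dominant $\la$ we have $\la J(w)\le h(\la)\,d(y,wy)$, as one sees by taking powers of $w\in\Ga$. By (L2),
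\begin{equation} \label{lower_eq}
\la\, b_\xi(y,z)\le\la\,\kappa(y,z)\le h(\la)\,d(y,z)+C_0,\qquad C_0=C_0(\la).
\end{equation}

For $w\in\Ga\setminus\{1\}$ let $\tau(w)=\min_yd(y,wy)$, let $\Min(w)$ be the set where the minimum is attained, and let $\Ga_w$ be the centralizer of $w$ in $\Ga$. The following is in \cite{CS}; see also \cite[Lemma 2.1 and the proof of Lemma 2.2]{IK}.

\smallskip
\noindent (CS) For every $\ep>0$ the set $\Ga_w\backslash\{y:d(y,wy)\le\tau(w)+\ep\}$ is a deformation retract of $\Ga_w\backslash Y$.

\section{The distance at large scale} \label{dist}

\subsection{The distance is asymptotically Finsler: Outline of the proof}

\begin{thm} \label{dist_thm}
If $\Ga$ is regular, then $N(\kappa(y,z))/d(y,z)\to1$ uniformly, as $d(y,z)\to\infty$.
\end{thm}

The norm $N$ records the fastest progress that geodesics of $Y$ can make in each direction. We have to show that this speed is available in every flat. By (CS), a closed geodesic can be moved to any part of its compact flat without changing its length. Thus one fast closed geodesic makes its whole flat fast. By moving fast geodesics and splicing them, we produce fast flats that form long arithmetic progressions in $\Ga\backslash G$. In the limit these give a unipotent orbit, and Ratner's theorem finishes the proof.

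Throughout this section, $\la$ is a regular vector with $h(\la)=1$ that attains its maximum on $\cJ$ at a single point, $a_*$. Almost every regular direction is of this kind. The point $a_*$ is dominant, but it may be singular. Constants may depend on $\la$.

\subsection{Geodesics of bounded defect}
Define the {\em defects}
$$
\delta_\xi(y,z)=d(y,z)-\la\, b_\xi(y,z)\ge-C_0,\qquad \Delta(w)=\tau(w)-\la J(w)\ge0.
$$
The first is additive along geodesics. If it is bounded above and $d(y,z)\to\infty$, then $\kappa(y,z)/d(y,z)\to a_*$.

\begin{lem} \label{cone_lem}
Suppose that $\delta_\xi(y,z)\le C$. Let $g$ be a frame with $g^+=\xi$ and $\dist(go,fy)\le C$, and set $a=b_\xi(y,z)$. Then $|a-\kappa(y,z)|$ and $\dist(ge^ao,fz)$ are bounded in terms of $C$.
\end{lem}
\begin{proof}
By eq.~\ref{lower_eq}, $\la(\kappa-a)\le C+C_0$. All $\omega_i(\kappa-a)$ are nonnegative, so $\kappa-a$ is bounded. Suppose first that $go=fy$. Then $fz=ge^auo$, with $u$ upper unipotent. In any factor, the minor of $e^au$ with rows $1,\dots,i$ and columns $1,\dots,i-1,j$ equals $e^{\omega_i(a)}u_{ij}$. Its modulus is at most $e^{\omega_i(\kappa)}$. Hence $u$ is bounded. In general, $g$ differs from such a frame by a bounded upper triangular element $p$, and $e^{-a}pe^a$ is bounded because the $\alpha_i(a)$ are bounded below.
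\end{proof}

Set $\cW(C)=\{w\in\Ga:\gap(w)\ge1,\ \Delta(w)\le C\}$. Let $\cZ(C)\subset\Ga\backslash G$ be the closure of the set of frames of these elements. It is invariant under right translation by $A$. We call the next statement the {\em sliding lemma}.

\begin{lem} \label{slide_lem}
For every frame $g$ of every $w\in\cW(C)$ there is $y\in\Min(w)$ such that $\dist(fy,go)$ is bounded in terms of $C$.
\end{lem}
\begin{proof}
Let $0<\ep\le1$ and $Y_\ep=\{y:d(y,wy)\le\tau(w)+\ep\}$. For $y\in Y_\ep$ we have $\delta_{w^+}(y,wy)\le C+1$. By the preceding proof, in a frame at $fy$ with flag $w^+$ the element $w$ is a diagonal matrix times a bounded unipotent one. Since $\gap(w)\ge1$, it is diagonalized by a bounded unipotent matrix; one solves for the entries in the order of their distance from the diagonal. Thus $f(Y_\ep)$ is at a bounded distance from the flat $gAo$.

By (L1), $\Ga_w\simeq\Z^r$ acts on this flat as a lattice of translations. The map $B_{w^+}:Y\to\fa$ is equivariant, hence it induces a homotopy equivalence from $\Ga_w\backslash Y$ to an $r$-torus. By (CS), its restriction to $\Ga_w\backslash Y_\ep$ is a homotopy equivalence too, and therefore it is onto. So some $y\in Y_\ep$ has $B_{w^+}(y)=B_{w^+}(go)$, and $fy$ is at a bounded distance from $go$. Now let $\ep\to0$.
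\end{proof}

\subsection{Proof of the asymptotics}
The theorem is a consequence of the two lemmas below, whose proofs we postpone.

\begin{lem} \label{unip_lem}
For some $C$ the set $\cZ(C)$ contains an orbit of a root subgroup.
\end{lem}

\begin{lem} \label{dense_lem}
A closed $A$-invariant subset of $\Ga\backslash G$ that contains an orbit of a root subgroup is all of $\Ga\backslash G$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{dist_thm}]
By the lemmas, $\cZ(C)=\Ga\backslash G$. Let $g\in G$ and $T>0$. The frames of the elements with $\tau(w)\le T$ form finitely many compact $A$-orbits. Hence $g$ is a limit of frames $g'$ of elements $w\in\cW(C)$ with $\tau(w)>T$. Take $y\in\Min(w)$ near $g'o$ by the sliding lemma. Let $z$ be the point at distance $T$ from $y$ on the geodesic to $wy$. Then $\delta_{w^+}(y,z)\le C+C_0$. By Lemma~\ref{cone_lem}, $fz$ is within $o(T)$ of $g'e^{Ta_*}o$.

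Thus, uniformly in $g$, points of $Y$ that map near $go$ and $ge^{Ta_*}o$ are at distance at most $T+o(T)$. Changing the frame, we get the same for the Weyl images of $a_*$. As $\la$ varies, the closed convex hull of these points is $\cJ$. Concatenating segments along a flat, we obtain $d\le(1+o(1))N(\kappa)$. The opposite inequality holds by the definition of $N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{unip_lem}]
Sequences are indexed by $j$, and we pass to subsequences freely.

\medskip
\noindent{\em Step 1: A recurrent geodesic.}
Since $h(\la)=1$, there are long segments whose defect, for a suitable flag, is small compared to their length. By additivity, they contain arbitrarily long segments of defect at most $1$. All subsegments of those have defect at most $1+2C_0$.

Consider the pairs $(y(\cdot),g)$, where $y(\cdot)$ is a unit speed geodesic and $g$ is a frame. Set $a(t)=b_{g^+}(y(0),y(t))$. Let $\Omega$ be the set of pairs, modulo $\Ga$, such that
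$$
\delta_{g^+}(y(s),y(t))\le1+2C_0\ \ (s<t),\qquad \dist(fy(t),ge^{a(t)}o)\le C_1\ \ (t\in\R).
$$
It is compact, and by Lemma~\ref{cone_lem} it is nonempty for large $C_1$. It carries the flow $(y(\cdot),g)\mapsto(y(t+\cdot),ge^{a(t)})$, and $a(t)/t\to a_*$ uniformly.

Restrict the flow to a minimal subset. The cocycle $t-\la a(t)$ is bounded. Suppose that $\alpha_i(a_*)=0$. The increments of $\alpha_i(a(t))$ are bounded below. They are also bounded above, since otherwise a large increment would recur with positive frequency and produce linear growth. By the Gottschalk--Hedlund theorem, these bounded cocycles are continuous coboundaries. The returns of an orbit now give $g\in G$, $y_0\in Y$, $t_j\to\infty$, $\ga_j\in\Ga$ and $a_j\in\fa$ such that
\begin{equation} \label{ret_eq}
\ga_j^{-1}ge^{a_j}\to g,\qquad a_j/t_j\to a_*,\qquad d(y_0,\ga_jy_0)-\la(a_j)\to0,
\end{equation}
and $\alpha_i(a_j)\to0$ whenever $\alpha_i(a_*)=0$.

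\medskip
\noindent{\em Step 2: Returns along a wall.}
If $a_*$ is singular, we set $b=a_*$ and keep $g,\ga_j,t_j$.

Suppose that $a_*$ is regular. Let $\cZ_0\subset\Ga\backslash G$ be the set of frames whose pair of flags is the limit of pairs $(w^+,w^-)$, where $w\in\Ga$, $\gap(w)\to\infty$ and $\Delta(w)\to0$. It is compact and $A$-invariant. By eq.~\ref{ret_eq} and (P1), it is not empty. Since $r\ge2$, there is a singular dominant $b\ne0$. We replace $g$ by a frame in $\cZ_0$ that is recurrent under $e^{tb}$, and we choose new $\ga_j\in\Ga$ and $t_j\to\infty$ with $\ga_j^{-1}ge^{t_jb}\to g$.

In both cases set $I=\{i:\alpha_i(b)=0\}$. Conjugating $\Ga$, we assume that $g=1$. By (P1),
\begin{equation} \label{loop_eq}
\ga_j=g_j\,e^{b_j}\exp(s_jZ_j)\,g_j^{-1},
\end{equation}
where $g_j\to1$, $b_j\in\fa_I$, $b_j/t_j\to b$, $0\le s_j\to0$, and $Z_j\to Z$ are unit vectors in the Lie algebra of $L$. The ratio of two eigenvalues in the same block is $1+O(s_j)$. Hence (L5) yields
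\begin{equation} \label{liouv_eq}
s_j\ge e^{-C_2t_j}.
\end{equation}

If $\langle\xi_i,\eta_i^0\rangle\ne0$ for all $i\notin I$, then $e^{tb}\xi$ converges exponentially to a flag $\pr\xi\in L\xi^0$. In the same way we define $\pr\eta=\lim e^{-tb}\eta\in L\eta^0$.

By (L3) and (P1), there are $\theta\in\Ga$ with a block Gauss decomposition $\theta=u^-\ell u^+$, where $\ell\in L\exp\fa_I$ has its $L$-component in any given open set. We fix $\theta$ so that:

\smallskip
\noindent i) the $L$-component of $\ell$ has all gaps greater than $1$, and its attracting flag $\ell^+\in L\xi^0$ is not fixed by $Z$;

\noindent ii) the flag $\ell\xi^0$ is opposite to $\eta^0$ and is not fixed by $Z$.

\medskip
\noindent{\em Step 3: Flats that follow many returns.}
We claim that there are $C$ and $\ell_1\in L$, with $\ell_1\xi^0$ not fixed by $Z$, such that the following holds. For every integer $q\ge1$ there are, along a subsequence, $w_j\in\cW(C)$ with
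\begin{equation} \label{follow_eq}
\pr(\lim w_j^+)=\ell_1\xi^0,\qquad \pr(\lim\ga_j^qw_j^-)=\ell_1\eta^0.
\end{equation}
The point is that $C$ does not depend on $q$.

Let $a_*$ be singular. Set $w_j=\theta\ga_j^q$. Since $e^{b_j}u^-e^{-b_j}$ and $e^{-b_j}u^+e^{b_j}$ tend to $1$, the element $(u^-)^{-1}w_ju^-$ has the form $\ep_j\ell e^{qb_j}\ep_j'$ of (P1). Hence $\gap(w_j)\ge1$ for large $j$, and $J(w_j)-qb_j$ has a limit that does not depend on $q$. Moreover, $w_j^+\to u^-\ell^+$ and $w_j^-\to\ell^-$, where $\ell^-\in L\eta^0$ is the repelling flag of $\ell$. Therefore
$$
\ga_j^qw_j^-=\theta^{-1}w_j^-\to(u^+)^{-1}\ell^-.
$$
This gives eq.~\ref{follow_eq}, with $\ell_1$ a frame of $(\ell^+,\ell^-)$. Finally, $\tau(w_j)\le d(y_0,\theta y_0)+q\,d(y_0,\ga_jy_0)$ and $b_j-a_j\to0$. By eq.~\ref{ret_eq}, $\limsup\Delta(w_j)$ is bounded independently of $q$.

Let $a_*$ be regular. Call a sequence {\em negligible} if it is $O(e^{-ct_j})$ for every $c$. The maps $\ga_j^{\pm1}$ are $e^{O(t_j)}$-Lipschitz on flags, so they keep negligible distances negligible. By induction on $q\ge0$ we construct $v_j\in\Ga$ such that
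\begin{equation} \label{ind_eq}
\Delta(v_j)\to0,\quad \ga_j^qv_j^-\to\eta^0,\quad e^{-\gap(v_j)}\text{ and }\dist(v_j^+,\xi^0)\text{ are negligible.}
\end{equation}
For $q=0$ this follows from $g\in\cZ_0$. Note that, by eq.~\ref{loop_eq}, $\ga_j^{-1}$ takes flags tending to $\eta^0$ to flags tending to $\eta^0$. Also $\ga_j^{-1}\xi^0\to\xi^0$.

Given $v_j$, set $\hat v_j=\ga_j^{-1}v_j\ga_j$. By these remarks, $(\hat v_j^+,\hat v_j^-)\to(\xi^0,\eta^0)$. By the sliding lemma, there is a convergent sequence $y_j\in\Min(\hat v_j)$. Choose indices $j'>j$ so large that $e^{-\gap(\hat v_{j'})}$ and $\dist(\hat v_{j'}^+,\xi^0)$ are less than $e^{-jt_j}$, and set $v_j'=\hat v_{j'}\hat v_j$. Then
$$
\tau(v_j')\le d(y_j,\hat v_{j'}y_j)+d(y_j,\hat v_jy_j)=\tau(\hat v_{j'})+\tau(\hat v_j)+o(1).
$$
By (P2), $J(v_j')=J(\hat v_{j'})+J(\hat v_j)+o(1)$. Also by (P2), the attracting and the repelling flags of $v_j'$ are at negligible distances from $\hat v_{j'}^+$ and $\hat v_j^-=\ga_j^{-1}v_j^-$ respectively. Thus $v_j'$ satisfies eq.~\ref{ind_eq} for $q+1$.

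Now set $w_j=\theta v_j$. By ii) and (P2), $w_j^+\to\theta\xi^0$, the distance from $w_j^-$ to $v_j^-$ is negligible, and $J(w_j)-J(v_j)$ has a limit independent of $q$. By the sliding lemma, $\Min(v_j)$ meets a ball independent of $q$, for large $j$. Hence $\tau(w_j)\le\tau(v_j)+C_3$. This proves the claim, with $\ell_1$ a frame of $(\ell\xi^0,\eta^0)$.

\medskip
\noindent{\em Step 4: Progressions.}
By eq.~\ref{liouv_eq}, there is $q_0$ with $e^{-q_0\alpha_i(b_j)}=o(s_j)$ for all $i\notin I$. Let $q_0\le l\le q-q_0$. The element $\ga_j^lw_j\ga_j^{-l}\in\cW(C)$ has the flags $\ga_j^lw_j^+$ and $\ga_j^{l-q}(\ga_j^qw_j^-)$. Up to errors $o(s_j)$, they are the images under $g_j\exp(ls_jZ_j)$ of
$$
\pr(g_j^{-1}w_j^+)\qquad\text{and}\qquad\exp(-qs_jZ_j)\pr(g_j^{-1}\ga_j^qw_j^-).
$$
This pair does not depend on $l$, and it tends to $(\ell_1\xi^0,\ell_1\eta^0)$. Consequently $\cZ(C)$ contains points
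$$
x_j\exp(ls_jZ'+o(s_j)),\qquad q_0\le l\le q-q_0,
$$
where $Z'=\Ad(\ell_1^{-1})Z$. Since $Z'$ does not fix $\xi^0$, it has a component $Z'_\beta\ne0$ in some root space.

Translate these points by $e^{c_j}$, where $c_j$ is the multiple of $\beta$ with $e^{-\beta(c_j)}s_j=q^{-1/2}$. Conjugation by $e^{-c_j}$ expands the root space of $\beta$ at a strictly higher rate than any other weight space. In the limit we obtain points $x\exp(lq^{-1/2}Z'_\beta)\in\cZ(C)$, for $q_0\le l\le q-q_0$. Center these progressions and let $q\to\infty$. We get a full orbit of $\exp(\R Z'_\beta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{dense_lem}]
Let $U$ be the root subgroup. The points whose $U$-orbits lie in the given set form a nonempty, compact, $AU$-invariant set. It carries an $A$-invariant probability measure. The groups in (L4) satisfy $H_{xa}=a^{-1}H_xa$. A recurrent point of a real diagonalizable flow on a Grassmannian is fixed. Hence, by Poincar\'e recurrence, $A$ normalizes $H=H_x$ for some $x$. After a conjugation, $x$ is the identity coset.

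The Lie algebra of $H$ is a sum of root spaces and of a subspace of $\fa$. In particular, $H$ is generated by unipotent and real diagonalizable one-parameter groups. By the Borel density theorem, the cocompact lattice $\Ga\cap H$ is Zariski dense in $H$. By (L5), $H$ is reductive. Thus its roots are those of a partition of the coordinates into blocks. If $H\ne G$, then $H$ is centralized by a noncompact subgroup of $A$. By (L1), some $\ga\in\Ga\setminus\{1\}$ commutes with $H$, and hence with $U$. But a matrix with distinct eigenvalues commutes with no nontrivial unipotent matrix. So $H=G$.
\end{proof}

\section{A Blaschke--Santal\'o inequality for flags} \label{flag}

This section does not involve $M$. For a probability measure $\mu=\mu'\sigma$ we set $\Ent\mu=\int\log\mu'\,d\mu\ge0$. The marginals of all couplings below have finite entropy.

\subsection{Grassmannians}
Consider the Grassmannian of $j$-planes in $\R^q$, $0<j<q$. We represent planes by unit decomposable $j$-vectors, and we set $c(E,F)=-q\log|\langle E,F\rangle|$. The group $\SL(q,\R)$ acts on $E$ in the standard way, and on $F$ by the dual representation. The measure $e^c\sigma\otimes\sigma$ is invariant. Hence so is the quantity $\int c\,d\pi-\Ent\mu-\Ent\nu$, for a coupling $\pi$ of $\mu$ and $\nu$.

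\begin{lem} \label{gr_lem}
An optimal coupling $\pi$ of $\mu$ and $\nu$ satisfies
$$
\int c\,d\pi\le\Ent\mu+\Ent\nu.
$$
If $j=1$ and equality holds, then, after the action of an element of $\SL(q,\R)$, we have $\mu=\nu=\sigma$ and $E=F$ almost surely. The inequality also holds for the pairing $\langle E,gF\rangle$, if $|\det g|=1$. For $j=1$ equality then still implies that $\mu$ is equivalent to $\sigma$.
\end{lem}
\begin{proof}
Let $\mathcal C$ be the cone of decomposable $j$-vectors, with the measure $q\,t^{q-1}dt\,d\sigma$ in polar coordinates. This measure is invariant under linear maps of determinant $\pm1$, and the unit ball has measure $1$. We first show that
\begin{equation} \label{bs_eq}
|K_1|\,|K_2|\le1
\end{equation}
for all compact, centrally symmetric $K_1,K_2\subset\mathcal C$ with $\langle K_1,K_2\rangle\le1$.

Fix a unit vector $e$, and write $j$-vectors as $v+e\wedge w=(v,w)$, where $v,w$ are multivectors of $e^\perp$. The section of $\mathcal C$ with a fixed $v\ne0$ is a linear space, and so is the section with a fixed $w\ne0$. In each case a group of shears acts on the sections transitively by translations. Hence the conditional measures on the sections are Lebesgue. Set
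\begin{align*}
K_1'&=\mathcal C\cap\{(v,\tfrac12(w_1-w_2)):(v,w_1),(v,w_2)\in K_1\},\\
K_2'&=\mathcal C\cap\{(\tfrac12(v_1+v_2),w):(v_1,w),(v_2,-w)\in K_2\}.
\end{align*}
By the Brunn--Minkowski inequality and the symmetry of $K_2$, we have $|K_i'|\ge|K_i|$. The pairing of the two displayed elements is the mean of $\langle(v,w_1),(v_1,w)\rangle$ and $\langle(v,w_2),(v_2,-w)\rangle$. Thus $\langle K_1',K_2'\rangle\le1$. Moreover, $K_i'\subset\frac12(K_i+R_eK_i)$, where $R_e$ is the reflection in $e^\perp$.

Among the admissible pairs in a fixed ball whose measures are at least the given ones, choose a pair minimizing $\int h_1^2\,d\sigma$, where $h_1$ is the support function of $K_1$. It exists, by Hausdorff compactness and the upper semicontinuity of measure. By strict convexity, $h_1$ is invariant under all $R_e$ on the unit sphere of $\mathcal C$. Hence it equals a constant $t$ there. Then $K_1$ and $K_2$ lie in the balls of radii $t$ and $1/t$, which proves eq.~\ref{bs_eq}. By the invariance of the measure, it holds for the pairing $\langle\cdot,g\,\cdot\rangle$ as well.

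Let $\varphi(E)+\psi(F)\le c(E,F)$, with $\varphi,\psi$ continuous. Apply eq.~\ref{bs_eq} to the sets with radial functions $e^{\varphi/q}$ and $e^{\psi/q}$. We get $\int e^\varphi d\sigma\int e^\psi d\sigma\le1$. The number
\begin{equation} \label{gibbs_eq}
\Ent\mu+\log\int e^\varphi d\sigma-\int\varphi\,d\mu
\end{equation}
is the entropy of $\mu$ relative to the normalized measure $e^\varphi\sigma$, so it is nonnegative. The same holds for $\nu$ and $\psi$. Kantorovich duality \cite[Theorem 5.10]{Vi} now gives the inequality.

Let $j=1$, and suppose that equality holds. Along a maximizing sequence $(\varphi,\psi)$ the relative entropies~\eqref{gibbs_eq} tend to $0$, and $|K_1||K_2|\to1$. Normalize $|K_1|=1$. Only ellipsoids give equality in the Blaschke--Santal\'o inequality \cite{MP}. By John's theorem and compactness, there are unimodular maps $g_l$ after which the convex hull of $K_1$ tends to the unit ball. Then $K_1$ and $K_2$ tend to the ball in measure. By Pinsker's inequality, the images of $\mu$ and $\nu$ tend to $\sigma$ in total variation. The $g_l$ are bounded, since otherwise the images of $\mu$ would concentrate on a proper subspace. In the limit $\mu=\nu=\sigma$, and then $\int c\,d\pi=0$. The same argument applies to the modified pairing.
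\end{proof}

\subsection{Complete flags}
For $(\xi,\eta)\in\cF\times\cF^*$ and dominant $\la$ set
$$
c_i(\xi,\eta)=-\log|\langle\xi_i,\eta_i\rangle|\ge0,\qquad c_\la=\sum\la_ic_i.
$$
Let $\varpi$ be the sum of the positive roots. The measure $e^{c_\varpi}\sigma\otimes\sigma$ is $G$-invariant, and hence so is the functional
$$
\cE(\pi)=\int c_\varpi\,d\pi-\Ent\mu-\Ent\nu
$$
of a coupling $\pi$ with marginals $\mu,\nu$.

We record a formula for the derivative of $c_\la$. For opposite flags, let $\Pi_i$ be the projection of $\R^m$ onto $\xi_i$ along the annihilator of $\eta_i$. For skew-symmetric $W$,
\begin{equation} \label{twist_eq}
\frac{d}{dt}\Big|_{t=0}c_\la(e^{tW}\xi,\eta)=-\tr(\Lambda W),\qquad\Lambda=\sum\la_i\Pi_i.
\end{equation}
In an orthonormal basis adapted to $\xi$, the matrix $\Lambda$ is upper triangular with a fixed diagonal. So it is determined by its skew-symmetric part. It follows that, for regular $\la$, the map $\eta\mapsto d_\xi c_\la(\xi,\eta)$ is a diffeomorphism from the set of flags opposite to $\xi$ onto $T_\xi^*\cF$.

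\begin{thm} \label{flag_thm}
Let $\la$ be regular and let $u:\cF\to\R$ be Lipschitz. Let $\pi$ be a coupling such that, for $\pi$-almost every $(\xi,\eta)$, the function $u+c_\la(\cdot,\eta)$ attains its minimum at $\xi$.

\noindent 1. We have $\cE(\pi)\le0$.

\noindent 2. There is a nonempty open cone of $\la$ for which the equality $\cE(\pi)=0$ implies the following. The measure $\mu$ is equivalent to $\sigma$; there is $x\in X$ such that $u(\xi)-\la B_\xi(x)$ is constant; and $x$ lies in the flat of $\pi$-almost every pair.
\end{thm}
\begin{proof}
1. The hypothesis implies that $\pi$ is optimal for $c_\la$. For $\Theta\subset\{1,\dots,r\}$ consider the partial flags $(\xi_i)_{i\in\Theta}$. Let $\varpi_\Theta$ be the sum of the roots in the corresponding unipotent radical; it is a positive combination of the $\omega_i$, $i\in\Theta$. It defines a functional $\cE_\Theta$ as above. We prove two statements by induction on $|\Theta|$. In both, $\la$ is dominant and supported in $\Theta$.

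\smallskip
\noindent a) Some $c_\la$-optimal coupling of any given marginals has $\cE_\Theta\le0$.

\noindent b) If $\la_i>0$ for all $i\in\Theta$, then every $c_\la$-optimal coupling has $\cE_\Theta\le0$.
\smallskip

Let $\Theta'=\Theta\setminus\{i\}$. In the factor concerned, we label subspaces by their dimensions. Let $p<i<q$ be the neighbors of $i$ in $\Theta\cup\{0,m\}$, and set $c_0=c_m=0$. Then
$$
c_{\varpi_\Theta}-c_{\varpi_{\Theta'}}=(q-p)c_i-(q-i)c_p-(i-p)c_q.
$$
Over an opposite pair of $\Theta'$-flags, the fibers are Grassmannians of $\xi_q/\xi_p$ and $\eta_q/\eta_p$. The induced pairing of these two spaces has determinant $\pm e^{c_p-c_q}$, and it pairs $\xi_i/\xi_p$ with $\eta_i/\eta_p$ to $\pm e^{c_p-c_i}$. Hence the displayed difference is the cost in Lemma~\ref{gr_lem}, for this pairing rescaled to determinant $\pm1$. Given a coupling $\pi_1$ of finite cost of the projected marginals, lift it to a coupling $\pi'$ by coupling the conditional measures optimally. By the chain rule for entropy and Lemma~\ref{gr_lem},
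\begin{equation} \label{lift_eq}
\cE_\Theta(\pi')\le\cE_{\Theta'}(\pi_1).
\end{equation}
By induction, this proves a) when some $\la_i$, $i\in\Theta$, vanishes.

Otherwise, write $\la=t\varpi_\Theta+\la'$, where $t>0$ and $\la'$ is dominant with smaller support. Let $\pi$ be $c_\la$-optimal, and let $\pi'$ be given by a) for $\la'$. Then
\begin{equation} \label{comp_eq}
t\,(\cE_\Theta(\pi)-\cE_\Theta(\pi'))\le\int c_{\la'}\,d\pi'-\int c_{\la'}\,d\pi\le0.
\end{equation}
This proves b), and the remaining case of a).

\smallskip
2. Let $\Theta_s=\{1,\dots,s\}$, and take the cone of all $\la=\sum_st_s\varpi_{\Theta_s}$ with $t_s>0$. For such $\la$ the induction removes the indices in decreasing order, and all fibers are projective spaces.

If $\cE(\pi)=0$, then eq.~\ref{comp_eq} shows that the projection $\pi_1$ of $\pi$ is $c_{\la'}$-optimal. Take its lift for $\pi'$. We find that $\cE_{\Theta'}(\pi_1)=0$, and that equality holds in eq.~\ref{lift_eq}. We continue down to $\Theta_1$. By Lemma~\ref{gr_lem}, all the conditional measures of $\mu$ are equivalent to the invariant ones. Hence $\mu$ is equivalent to $\sigma$. Changing the base point to $x$ replaces $u$ by $u-\la B_\xi(x)$. By Lemma~\ref{gr_lem}, we can do this so that $\Pi_1$ is almost surely an orthogonal projection.

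By eq.~\ref{twist_eq}, $du(W)=\tr(\Lambda W)$ almost everywhere. We work in the first factor. Suppose that $\Pi_1,\dots,\Pi_{s-1}$ are orthogonal, where $2\le s<m$. Then $du(W)=\tr(\Lambda_sW)$, with $\Lambda_s=\sum_{i\ge s}\la_i\Pi_i$. This vanishes for the rotations of $\xi_s$. Hence $u$ does not depend on $\xi_1,\dots,\xi_{s-1}$. Neither does $\Lambda_s$, which is determined by $du$ and by the $\xi_i$, $i\ge s$. Neither does its spectral projection $\Pi_s$. But $\ker\Pi_s\subset\ker\Pi_1=\xi_1^\perp$ for almost every line $\xi_1\subset\xi_s$. Thus $\Pi_s$ is orthogonal.

So all the projections of the first factor are orthogonal. The cost of that factor vanishes, and $u$ does not depend on the first flag. The projection $\pi''$ of $\pi$ to the remaining factors satisfies the hypothesis of the theorem. Since projections do not increase entropy, $\cE(\pi'')\ge\cE(\pi)=0$. We conclude by induction on $k$.
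\end{proof}

\section{The Liouville measure} \label{liou}

\subsection{Finsler asymptotics force symmetry: Outline of the proof}
In this section $\Ga\subset G$ is any torsion-free, cocompact lattice.

\begin{thm} \label{vol_thm}
Suppose that $N(\kappa(y,z))/d(y,z)\to1$ as $d(y,z)\to\infty$. Then $Y$ is isometric to $X$ with a $G$-invariant riemannian metric.
\end{thm}

We describe a typical vector of $T_yY$ by a momentum $\la\in\fa$ and a flag $\xi$, and we bound the density of the Liouville measure in these coordinates from above. The $r$ directions of $\la$ are controlled by the Hessian of $h^2$. The $n-r$ directions of $\xi$ are controlled by the roots and by Theorem~\ref{flag_thm}. The result is that the unit ball of $T_yY$ has, on average, at most the euclidean volume. Since it is a euclidean ball, all the estimates are equalities.

Set $H=h^2/2$ and $H^*=N^2/2$. Let $\cL=dv\,dy$ be the Liouville measure on $TM$, and let $\cH$ be the Hausdorff measure of dimension $n-r$. The volume of the unit ball in $\R^l$ is $o_l$.

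\subsection{Subsolutions}

\begin{lem} \label{sub_lem}
For each dominant $\la\ne0$ there is a function $u=u_\la$ on $Y\times\cF$ with the following properties.

\noindent 1. The function $u(y,\xi)-\la B_\xi(y)$ is continuous and $\Ga$-invariant.

\noindent 2. Locally, $u$ is semiconvex in $(y,\xi)$ and $C^{1,1}$ in $y$. The vector $p_\la(y,\xi)=-\nabla_yu$ is continuous, and $|p_\la|\le h(\la)$.

\noindent 3. The set $\Sigma_{y,\la}=p_\la(y,\cF)\subset T_yY$ is a finite union of Lipschitz images of compact subsets of $\R^{n-r}$, with bounds uniform in $y$. The map $p_\la(y,\cdot)$ is differentiable almost everywhere and satisfies the area formula.
\end{lem}
\begin{proof}
Set
$$
u_0(y,\xi)=\sup_{z\in Y,\ t\ge1}\Big[\la B_\xi(z)-\frac{d(y,z)^2}{2t}-tH(\la)\Big].
$$
By eq.~\ref{lower_eq}, the invariant function $u_0-\la B_\xi(y)$ lies between $-H(\la)$ and $C_0$. Concatenation of paths shows that $u_0$ is $h(\la)$-Lipschitz in $y$. For the pairs $(z,t)$ that come within $1$ of the supremum, both $d(y,z)/t$ and $\la(\kappa-b_\xi)(z,y)$ are bounded. By the first bound and Hessian comparison, $-d(\cdot,z)^2/2t$ is uniformly semiconvex near $y$. By the second, $\|\xi_i\|_{fz}$ is comparable to its maximum over $\cF$ whenever $\la_i>0$. So $\la B_\xi(z)$ has bounded derivatives in a neighborhood of $\xi$ of fixed size. Thus $u_0$ is locally semiconvex.

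For small $\ep$ set $u(y,\xi)=\min_z[u_0(z,\xi)+d(y,z)^2/2\ep]$. A minimizer has $d(y,z)\le\ep h(\la)$. Hence $u$ is semiconcave and $h(\la)$-Lipschitz in $y$. In a chart, on the region $|y-z|=O(\ep)$, the expression in brackets becomes convex in $(y,z,\xi)$ after we add $C(|y|^2+|\xi|^2)$. Therefore its minimum $\phi=u+C(|y|^2+|\xi|^2)$ is convex. This proves 1 and 2.

Let $\zeta,\zeta'$ be subgradients of $\phi(y,\cdot)$ at $\xi,\xi'$. We bound $\phi(y+e,\xi')$ from below by the supporting plane at $(y,\xi)$, and from above by semiconcavity at $(y,\xi')$. Optimizing in $e$, we get
$$
|p_\la(y,\xi)-p_\la(y,\xi')|^2\le C\langle\xi-\xi',\zeta-\zeta'\rangle.
$$
Thus $\xi$ and $p_\la$ are Lipschitz functions of $\xi+\zeta$. Almost everywhere, the Jacobian of the second vanishes where that of the first does. Hence $p_\la(y,\cdot)$ takes null sets to $\cH$-null sets. It is pointwise Lipschitz where $\phi(y,\cdot)$ is twice differentiable. The theorems of Alexandrov and Stepanov now give 3.
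\end{proof}

\subsection{The distribution of the momentum}
Let $y(t)$ be the geodesic with initial velocity $v$. We apply the theorem of Oseledets to the norms $\|\cdot\|_{fy(t)}$. For almost every $v$ the {\em drift} $\rho(v)=\lim\kappa(y(0),y(t))/t$ exists, and $b_\xi(y(0),y(t))/t\to\rho(v)$ for some flag $\xi$. Since geodesics are minimizing, our hypothesis says that $N(\rho(v))=|v|$. Choose a dominant {\em momentum} $\la(v)\in\partial H^*(\rho(v))$, as a measurable function of $\rho(v)$. It is invariant under the flow, and $h(\la(v))=|v|$.

Let $\la_0\ne0$ be dominant. Along the geodesic,
$$
|\dot y-p_{\la_0}(y,\xi)|^2\le|v|^2+h(\la_0)^2+2\frac{d}{dt}u_{\la_0}(y,\xi).
$$
Taking time averages, we obtain
\begin{equation} \label{eg_eq}
\limsup_{T\to\infty}\frac1T\int_0^T|\dot y-p_{\la_0}(y,\xi)|^2dt\le2\big[H(\la_0)+H^*(\rho)-\la_0(\rho)\big].
\end{equation}
By Birkhoff's theorem, for each flow-invariant set $E$ of finite measure,
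\begin{equation} \label{eg2_eq}
\int_E\dist(v,\Sigma_{y,\la_0})^2\,d\cL\le2\int_E\big[H(\la_0)+H^*(\rho)-\la_0(\rho)\big]\,d\cL.
\end{equation}

\begin{lem} \label{ac_lem}
The images of $\cL$ under $\la$ and $\rho$ are absolutely continuous. For almost every $v$ the Hessian $H''(\la(v))$ exists and is nondegenerate.
\end{lem}
\begin{proof}
Let $\rho_0\in\partial H(\la_0)$. The bracket in eq.~\ref{eg2_eq} is at most $\langle\la-\la_0,\rho-\rho_0\rangle$. If this is at most $\ep^2$ on $E$, then half of $E$ lies within $2\ep$ of $\Sigma_{y,\la_0}$. By Lemma~\ref{sub_lem},
\begin{equation} \label{tube_eq}
\cL(E)\le C(\la_0)\,\ep^r.
\end{equation}
On the graph of $\partial H$, both $\la$ and $\rho$ are $1$-Lipschitz functions of $s=\la+\rho$. By eq.~\ref{tube_eq}, the image of $\cL$ under $s$ has finite upper density at each $s_0\ne0$. Hence it is absolutely continuous.

Suppose that $\la$ and $\rho$ are differentiable at a Lebesgue point $s_0$, and that $d\la$ or $d\rho$ is singular there. The nonnegative form $\langle d\la\,e,d\rho\,e\rangle$ is then at most $1/2$ on ellipsoids $O$ of arbitrarily large volume. Applying eq.~\ref{tube_eq} to $E=\{s\in s_0+\ep O\}$, we see that the density at $s_0$ is zero. Thus $d\la$ and $d\rho$ are invertible at $s(v)$ for almost every $v$. The claims follow from the area formula and Alexandrov's theorem.
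\end{proof}

In particular, $\la$ and $\rho=\nabla H(\la)$ are almost everywhere regular. Write $\cL=\int\cL_\la\,d\la$, where $\cL_\la$ is a flow-invariant measure of mass $D(\la)$. The next three lemmas hold for almost every $\la$ with $D(\la)>0$. We fix such a $\la$ and drop it from $u_\la$ and $p_\la$.

\begin{lem} \label{center_lem}
We have $\cL_\la=\vartheta\sqrt{\det H''(\la)}\;\cH|_{\Sigma_{y,\la}}\,dy$, where the density $\vartheta$ satisfies $\int\vartheta^{2/r}d\cL_\la\le D(\la)$.
\end{lem}
\begin{proof}
Let $E_\ep$ be the set where $H''(\la)(\la(v)-\la,\la(v)-\la)\le\ep^2$. By Lebesgue differentiation, $\ep^{-r}\cL|_{E_\ep}$ converges weakly to $o_r(\det H'')^{-1/2}\cL_\la$. For $\la_0=\la$, twice the bracket in eq.~\ref{eg2_eq} equals the quadratic form above, up to $o(\ep^2)$. So the mean of $\ep^{-2}\dist(v,\Sigma_{y,\la})^2$ over $E_\ep$ is at most $r/(r+2)+o(1)$.

Let $t\ge0$ be a continuous function on $TM$ with compact support. Clearly,
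$$
\int_{E_\ep}(t^2-\ep^{-2}\dist^2)\,d\cL\le\int(t^2-\ep^{-2}\dist^2)_+\,d\cL.
$$
The Minkowski content of a compact rectifiable set equals its Hausdorff measure \cite[3.2.39]{Fe}. We apply this to small pieces of $\Sigma_{y,\la}$, and use dominated convergence in $y$. The right side is then at most $\frac{2o_r\ep^r}{r+2}\iint t^{r+2}d\cH\,dy+o(\ep^r)$. Hence
$$
\int t^2\,d\cL_\la\le\frac{r}{r+2}D(\la)+\frac{2}{r+2}\sqrt{\det H''}\iint t^{r+2}\,d\cH\,dy.
$$
This extends to bounded Borel functions $t$. Large multiples of indicator functions give the absolute continuity. Now take $t=\min(\vartheta,l)^{1/r}$, and let $l\to\infty$.
\end{proof}

\subsection{The distribution of the flags}
Since $\rho$ is regular, $\cL_\la$-almost every geodesic has opposite Oseledets flags $\xi=\xi(v)$ and $\eta=\eta(v)$. For $\la_0=\la$ the right side of eq.~\ref{eg_eq} vanishes. Hence
\begin{equation} \label{graph_eq}
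v=p(y,\xi(v))
\end{equation}
almost everywhere. Reversing time, we see that $v$ is also determined by $(y,\eta(v))$. By Lemma~\ref{center_lem} and the area formula, the image of $\cL_\la$ in the coordinates $(y,\xi)$ has the form
\begin{equation} \label{dens_eq}
1_{E_y}(\xi)\,\vartheta\sqrt{\det H''}\,\Jac p\ d\sigma\,dy,
\end{equation}
where $E_y\subset\cF$, and $\vartheta\Jac p>0$ on $E_y$. Jacobians and determinants on $\cF$ refer to $\sigma$.

Follow a typical geodesic $y(t)$. For flags $\xi'$ opposite to $\eta$ set
$$
\Psi_t(\xi')=u(y(t),\xi')+c_\la(\xi',\eta)-u(y(t),\xi)-c_\la(\xi,\eta).
$$
By eq.~\ref{graph_eq} and the bound $|p|\le|v|$,
\begin{equation} \label{mono_eq}
\frac{d}{dt}\Psi_t(\xi')=|v|^2-\langle p(y(t),\xi'),\dot y\rangle\ge\frac12|p(y(t),\xi')-p(y(t),\xi)|^2.
\end{equation}
Let $g(t)$ be the frame with flags $(\xi,\eta)$ and $B_\xi(g(t)o)=B_\xi(y(t))$. It is determined by $\dot y(t)$ up to signs. We have $g(t)=g(0)e^{a(t)}$, with $a(t)/t\to\rho$ as $t\to\pm\infty$. Thus $g(t)^{-1}\xi'\to\xi^0$ as $t\to-\infty$. By recurrence, $\dist(g(t)o,fy(t))$ is bounded along a sequence $t\to-\infty$. By Lemma~\ref{sub_lem}, $\Psi_t(\xi')$ is a continuous, $\Ga$-invariant function of $(y(t),\xi,\eta,\xi')$, and it vanishes for $\xi'=\xi$. So it tends to $0$ along that sequence. By eq.~\ref{mono_eq}, $\Psi_t\ge0$. In other words,
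\begin{equation} \label{min_eq}
u(y,\cdot)+c_\la(\cdot,\eta(v))\ \text{ attains its minimum at }\xi(v).
\end{equation}
Let $S=S(v)$ be the Hessian of this function at $\xi(v)$. It exists almost everywhere, by eq.~\ref{dens_eq} and semiconvexity. Set
$$
\mathcal V_y=\int_{E_y}\sqrt{\det S}\,d\sigma.
$$
Products and sums over $\beta$ below range over the positive roots.

\begin{lem} \label{root_lem}
We have $S>0$ almost everywhere, and
\begin{equation} \label{root_eq}
D(\la)\le\Big(\det H''(\la)\prod_\beta2\beta(\rho)\Big)^{1/2}\int_M\mathcal V_y\,dy.
\end{equation}
\end{lem}
\begin{proof}
Let $S_t=S(\dot y(t))$, and let $Q_t=|d_\xi p(y(t),\cdot)|^2$. These are quadratic forms on $T_\xi\cF$, and $Q_t>0$. By eq.~\ref{mono_eq} and Fatou's lemma, $S_{t'}-S_t\ge\int_t^{t'}Q$ for almost all $t<t'$. Hence $S_t>0$ and $\dot S_t\ge Q_t$ almost everywhere.

The frame $g(0)$ gives a basis of root vectors in $T_\xi\cF$, which we order in some fixed way. Let $S_\beta(t)$ be the pivots of $S_t$ in this basis, i.e., the ratios of consecutive leading principal minors. They are nondecreasing in $t$. If $S_t=U\operatorname{diag}(S_\beta)U^{\top}$, with $U$ lower unipotent, then the diagonal entries of $U^{-1}\dot S_t(U^{-1})^{\top}$ are the $\dot S_\beta$. Set $\chi_\beta=\dot S_\beta/S_\beta$. By Hadamard's inequality,
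$$
(\Jac p)^2=\det Q\le\det\dot S\le\det S\,\prod_\beta\chi_\beta.
$$
Passing to the frame $g(t)$ rescales the basis diagonally. Hence $e^{-2\beta(a(t))}S_\beta(t)$ and $\chi_\beta$ are functions of $\dot y(t)\in TM$. By recurrence and Birkhoff's theorem,
$$
\int\chi_\beta\,d\cL_\la\le2\beta(\rho)D(\la).
$$
Set $R=\vartheta\Jac p\,\big(\det S\prod_\beta2\beta(\rho)\big)^{-1/2}$. By the inequality of the means,
\begin{equation} \label{means_eq}
R^{2/n}\le\frac1n\Big(r\,\vartheta^{2/r}+\sum_\beta\frac{\chi_\beta}{2\beta(\rho)}\Big).
\end{equation}
With Lemma~\ref{center_lem} this gives $\int R^{2/n}d\cL_\la\le D(\la)$. By Jensen's inequality, $\int R^{-1}d\cL_\la\ge D(\la)$. In view of eq.~\ref{dens_eq}, this is eq.~\ref{root_eq}.
\end{proof}

Equality in eq.~\ref{root_eq} forces $R=1$ and equality in eq.~\ref{means_eq}. It therefore implies that
\begin{equation} \label{chi_eq}
\chi_\beta=2\beta(\rho)\quad\text{almost everywhere.}
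\end{equation}

We will need $S$ in the model. Suppose that $u(y,\cdot)=\la B_{(\cdot)}(ge^ao)+\text{const}$, where $g$ is a frame of $(\xi,\eta)$. Expanding the norms of the $\xi'_i$ to second order, we find that in the root basis of $g$,
\begin{equation} \label{model_eq}
S=\operatorname{diag}\big(\beta(\la)e^{2\beta(a)}\big).
\end{equation}
Let $v_0$ be the volume of $\cF$ in the $K$-invariant metric for which the elementary root vectors are orthonormal. For $u=0$ we get $\sqrt{\det S}=\mathcal V_0$, where $\mathcal V_0=v_0\prod_\beta\beta(\la)^{1/2}$.

\begin{lem} \label{area_lem}
For almost every $y$ we have $\mathcal V_y\le\mathcal V_0$. If $\mathcal V_y=\mathcal V_0$, then $\cE(\pi)=0$ for a coupling $\pi$ that is equivalent to the distribution of $(\xi(v),\eta(v))$ over $y$.
\end{lem}
\begin{proof}
We may assume that $\mathcal V_y>0$. After removing a null set, the map $T:\xi(v)\mapsto\eta(v)$ is injective on $E_y$. By eq.~\ref{min_eq}, $d_\xi u+d_\xi c_\la(\xi,T\xi)=0$. By eq.~\ref{twist_eq}, $T\xi$ is a smooth function of $(\xi,d_\xi u)$. So $T$ is differentiable almost everywhere, and $S=-\partial_\xi\partial_\eta c_\la\cdot dT$.

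The tensor $\partial_\xi\partial_\eta c_\la$ is $G$-invariant. Hence its determinant is a constant multiple of $e^{c_\varpi}$. The case $u=0$ identifies the constant, and we obtain
$$
\det S=\mathcal V_0^2\,e^{c_\varpi}\Jac T.
$$
By eq.~\ref{min_eq}, $c_\la(\xi,T\xi)$ is at most the oscillation of $u(y,\cdot)$. Thus $c_\varpi$ is bounded on the graph of $T$, and $\mathcal V_y<\infty$.

Let $\mu$ have the density $\mu'=1_{E_y}\sqrt{\det S}/\mathcal V_y$, let $\nu=T_*\mu$, and let $\pi$ be their coupling by $T$. The density of $\nu$ satisfies $\nu'\circ T=\mu'/\Jac T$. Therefore
$$
\mu'(\xi)\,\nu'(T\xi)=(\mathcal V_0/\mathcal V_y)^2\,e^{c_\varpi(\xi,T\xi)}.
$$
Both densities are square integrable, since $(\mu')^2\le C\Jac T$ and $(\nu'\circ T)^2\le C/\Jac T$. So the entropies are finite, and $\cE(\pi)=2\log(\mathcal V_y/\mathcal V_0)$. It remains to apply Theorem~\ref{flag_thm}.
\end{proof}

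\subsection{Proof of symmetry}
\begin{proof}[Proof of Theorem~\ref{vol_thm}]
Let $\fp$ be the space of symmetric elements of the Lie algebra of $G$. The radial density of the Lebesgue measure of $\fp$, on the dominant chamber, is $\iota(\la)=v_0\prod_\beta\sqrt2\,\beta(\la)$. By Lemmas~\ref{root_lem} and~\ref{area_lem}, for almost every $\la$,
\begin{equation} \label{final_eq}
D(\la)\le\vol(M)\,\big(\iota(\la)\,\iota(\nabla H(\la))\det H''(\la)\big)^{1/2}.
\end{equation}
Let $K_1,K_2\subset\fp$ be the $\Ad(K)$-orbits of the unit balls of $h$ and $N$. They are centrally symmetric, and $\langle K_1,K_2\rangle\le1$ by von Neumann's trace inequality. We integrate eq.~\ref{final_eq} over $\{h\le1\}$. Since $h(\la(v))=|v|$, the left side gives $o_n\vol(M)$. The Cauchy--Schwarz inequality, the area formula for $\nabla H$, and the Blaschke--Santal\'o inequality now yield
$$
o_n\le\big(\vol K_1\cdot\vol K_2\big)^{1/2}\le o_n.
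$$
Hence equality holds throughout. Equality in the Cauchy--Schwarz inequality shows that $D(\la)>0$ for almost every dominant $\la$ with $h(\la)\le1$. Fix a typical such $\la$ in the cone of Theorem~\ref{flag_thm}. Then eq.~\ref{chi_eq} holds, and $\mathcal V_y=\mathcal V_0$ for almost every $y$. By Theorem~\ref{flag_thm}, for these $y$ the set $E_y$ has full measure, and
\begin{equation} \label{F_eq}
u(y,\xi)=\la B_\xi(F(y))+e(y),
\end{equation}
where $F(y)\in X$ and $e(y)\in\R$.

The map $(x,e)\mapsto\la B_{(\cdot)}(x)+e$ is a proper, injective immersion of $X\times\R$ into $C(\cF)$. Indeed, the oscillation of $\la b_{(\cdot)}(x,x')$ is $\la\kappa(x,x')+\la\kappa(x',x)$, which is comparable to $\dist(x,x')$. Hence eq.~\ref{F_eq} extends to all $y$. Evaluating it at finitely many flags, we see that $F$ and $e$ are of class $C^1$.

By Theorem~\ref{flag_thm}, $F$ maps a typical geodesic into its flat. Write $F(y(t))=g(0)e^{\tilde a(t)}o$. By eq.~\ref{model_eq} and eq.~\ref{chi_eq}, the derivative of $\tilde a$ is $\rho$. Let $\rho_\xi$ be the tangent vector of type $\rho$ at $F(y)$ that points to $\xi$, and let $\la_\xi=-d(\la B_\xi)$. We have shown that
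$$
dF(p(y,\xi))=\rho_\xi,\qquad\langle p(y,\xi),\cdot\rangle=dF^*\la_\xi-de
$$
for almost all $(y,\xi)$, and hence for all.

The vectors $\rho_\xi$ span $T_{F(y)}X$, so $dF$ is invertible. The means of $\rho_\xi$ and $\la_\xi$ over the stabilizer of $F(y)$ vanish, so $de=0$. Thus the inner product that $dF$ induces on $T_{F(y)}X$ takes $\rho_\xi$ to $\la_\xi$ for every $\xi$. This condition determines the inner product, and it is $G$-equivariant. So it defines a $G$-invariant metric on $X$, for which $F$ is a local isometry. Since $Y$ is complete and $X$ is simply connected, $F$ is an isometry.
\end{proof}

\section{Rigidity} \label{rigid}

\subsection{The main theorem}

\begin{thm} \label{main_thm}
Let $M$ be a closed riemannian manifold without conjugate points. Suppose that a subgroup of finite index in $\pi_1(M)$ is isomorphic to a regular lattice in $G$. Then $M$ is locally symmetric. Its universal cover is $X$, up to a rescaling of the factors.
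\end{thm}
\begin{proof}
Apply Theorem~\ref{dist_thm} and Theorem~\ref{vol_thm} to the corresponding finite cover of $M$.
\end{proof}

\subsection{Examples: Hyperbolic planes and division algebras} \label{exam_sub}
\mbox{}

\smallskip
\noindent{\em Products of hyperbolic planes.} Let $m=2$ and $k\ge2$. A compact, irreducible quotient of $X$ has a finite cover whose fundamental group is a torsion-free lattice in $G$. By cocompactness, its elements are semisimple. By irreducibility, no component of a nontrivial element equals $\pm1$. Hence the lattice is regular, and Theorem~\ref{main_thm} applies to all of these quotients.

\smallskip
\noindent{\em Division algebras.} Let $m$ be an odd prime. Take a central division algebra of degree $m$ over a totally real field of degree $k\ge1$. The units of reduced norm one in an order form a cocompact, irreducible lattice in $G$. Every noncentral element generates a field of degree $m$ over the center, so its eigenvalues are distinct. Hence the torsion-free subgroups of finite index are regular. For $k=1$ we obtain compact quotients of the irreducible space $\SL(m,\R)/\SO(m)$.

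\medskip

On these manifolds the usual conditions on connecting geodesics and on curvature all coincide.

\begin{corol} \label{main_cor}
Let $M$ be a closed riemannian manifold that is homotopy equivalent to one of the spaces above. The following are equivalent:

\noindent 1. Each homotopy class of paths between any two points of $M$ contains exactly one geodesic;

\noindent 2. The metric has no conjugate points;

\noindent 3. The metric has nonpositive curvature;

\noindent 4. The metric is locally symmetric, of noncompact type.
\end{corol}
\begin{proof}
The implications $4\Rightarrow3\Rightarrow1\Rightarrow2$ are classical, and $2\Rightarrow4$ is Theorem~\ref{main_thm}.
\end{proof}

\end{document}
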